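\documentclass[10pt,notitlepage]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\V}{\mathbb{V}}
\renewcommand{\L}{\mathbb{L}}
\newcommand{\Qbar}{\overline{\Q}_p}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\ett}{\mathrm{\acute{e}t}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\isom}{\xrightarrow{\;\sim\;}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Rig}{Rig}
\DeclareMathOperator{\Fil}{Fil}
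\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\spf}{Spf}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{mainrmk}[mainthm]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{setup}[theorem]{Set-up}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Rigid connections and $p$-adic uniformization}
\author{Claude}
\date{Autonomous unpublished manuscript}

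\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety over $\Qbar$, with no hypothesis on $p$ or on the reduction of $X$. We prove that every cohomologically rigid connection on $X$, together with its complex Hodge filtration, comes from a de Rham $p$-adic local system. Esnault--Groechenig had constructed such local systems at almost all primes of good reduction. Combining this with the relative $p$-adic monodromy theorem, we obtain a non-archimedean counterpart of the rigidity theorems of Siu and Simpson: a cohomologically rigid representation of the topological or tempered fundamental group of the Berkovich space of $X$ is the monodromy of a map to a basic moduli space of local shtukas. We also show that every compact ball quotient of dimension at least two, arithmetic or not, has a finite \'etale cover carrying a de Rham local system with \'etale period map, at every prime.
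\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $p$ be any prime and let $X$ be a connected smooth projective variety over $\Qbar$. Fix an isomorphism $\iota\colon\Qbar\cong\C$, and write $C$ for the completion of $\Qbar$.

Relative $p$-adic Hodge theory attaches to a de Rham local system a filtered connection \cite{Scholze,LZ}, a $p$-adic differential equation with Frobenius structure \cite{DMY1}, and, by the relative $p$-adic monodromy theorem \cite{DMY2,Du}, a log $F$-isocrystal on an \'etale cover. It does not say which connections arise in this way. Over $\C$, and at large primes, rigidity is a sufficient condition. Call an integrable connection $E$ on $X$ \emph{cohomologically rigid} if it is irreducible, its determinant has finite order, and $H^1_{\dR}(X,\End^0E)=0$. Use the same term for local systems. Two theorems are known.
\begin{enumerate}
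\item[(a)] Simpson \cite{Simpson} proved that a rigid complex local system underlies a variation of Hodge structure. So a rigid representation of $\pi_1(X(\C))$ is the monodromy of a holomorphic period map, a phenomenon going back to Siu \cite{Siu}.
\item[(b)] Esnault--Groechenig \cite{EG20} proved that, on a sufficiently localized arithmetic model of a complex projective variety, rigid connections are $F$-isocrystals and come from crystalline local systems. The localization discards finitely many primes, among them all primes of bad reduction.
\end{enumerate}

In this article we prove a version of (b) at every prime and deduce a $p$-adic version of (a). In other words, we construct arrows
\begin{align*}
\{\text{cohomologically rigid connections}\}&\longrightarrow\{\text{de Rham local systems}\},\\
\{\text{cohomologically rigid representations of }\pi_1^{\mathrm{top}}(X_C^{\an})\}&\longrightarrow\{p\text{-adic period maps}\}.
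\end{align*}

For $n,m\ge1$, let $\Rig_{\dR}$ (resp.\ $\Rig_{\ett}$) be the set of isomorphism classes of cohomologically rigid connections (resp.\ \'etale $\Qbar$-local systems) on $X$ of rank $n$ whose determinant has order dividing $m$. By a theorem of Petrov \cite{Petrov}, each $\V\in\Rig_{\ett}$ descends to a de Rham local system over a finite extension of $\Q_p$. This gives a connection $\mathbf D(\V)$ on $X$, with a filtration that is well defined up to a shift (\S\ref{ss:descent}).

\begin{mainthm}\label{thm:A}
The map $\mathbf D$ is a bijection $\Rig_{\ett}\isom\Rig_{\dR}$. More precisely, every cohomologically rigid connection $E$ on $X$ has the following properties.
\begin{enumerate}
\item $E\cong\mathbf D(\V)$ for a unique cohomologically rigid $\Qbar$-local system $\V$.
\item Up to a shift, the $p$-adic Hodge filtration on $\mathbf D(\V)$ is the Hodge filtration of the complex variation of Hodge structure on $E\otimes_\iota\C$.
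\item Over a finite extension of $\Q_p$, there is an \'etale cover of $X^{\an}$ by generic fibers of strictly semistable formal schemes, on each of which $E$ is a direct summand of the connection underlying a log $F$-isocrystal. The complementary summand is a sum of cohomologically rigid connections on $X$.
\end{enumerate}
\end{mainthm}

A first consequence is a $p$-adic form of Yau's uniformization theorem. It includes non-arithmetic ball quotients, to which the theory of Shimura varieties does not apply.

\begin{maincor}\label{cor:ball}
Suppose that $K_X$ is ample and $d=\dim X\ge2$. The following are equivalent.
\begin{enumerate}
\item $\big(2(d+1)c_2(X)-d\,c_1(X)^2\big)\cdot K_X^{d-2}=0$.
\item Some connected finite \'etale cover $X'$ of $X$ carries a $\Qbar$-local system $\V$ of rank $d+1$, with a de Rham descent, such that the Hodge filtration of $E=\mathbf D(\V)$ consists of one line subbundle $\Fil^1$ and the Kodaira--Spencer map $T_{X'}\to\Hom(\Fil^1,E/\Fil^1)$ is an isomorphism.
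\end{enumerate}
\end{maincor}

Our second theorem concerns fundamental groups that are produced by bad reduction. Let $\Gamma$ be a discrete group and let $\widetilde X\to X_C^{\an}$ be a connected $\Gamma$-torsor for the \'etale topology. The main examples are the universal covering of the Berkovich space of $X_C$, and the Galois tempered coverings of Andr\'e \cite{Andre}. A representation $\rho\colon\Gamma\to\GL_n(C)$ defines a connection $E_\rho=(\mO_{\widetilde X}^{\,n},d)/\Gamma$, which is algebraic by GAGA. We call $\rho$ \emph{cohomologically rigid} if it is irreducible, $\det\rho$ has finite order, and $H^1_{\dR}(X_C,\End^0E_\rho)=0$.

\begin{mainthm}\label{thm:B}
Let $\rho\colon\Gamma\to\GL_n(C)$ be cohomologically rigid. Then there are a finite extension $F\subset\Qbar$ of $\Q_p$, a basic element $b$ and a cocharacter $\mu$ of $G=\Res_{F/\Q_p}\GL_n$, and a homomorphism $r\colon\Gamma\to J_b(\Q_p)$, with the following properties.
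\begin{enumerate}
\item The representation $\rho$ is isomorphic to the composite of $r$ with $J_b(\Q_p)\subset G(C)\to\GL_n(C)$, the last map being given by the inclusion $F\subset C$.
\item There is an $r$-equivariant morphism of diamonds over $C$
\[
\widetilde X\longrightarrow\Sht_{G,b,\mu,\GL_n(\mO_F)}
\]
to the moduli space of local shtukas. It induces a period map $\widetilde X\to\prod_{\sigma\colon F\to C}\mathrm{Fl}_{\mu_\sigma}$, whose component at the inclusion $F\subset C$ is given by the complex Hodge filtration of $E_\rho$.
\item If $\rho(\Gamma)$ is unbounded, then the period map is not constant.
\end{enumerate}
\end{mainthm}

\begin{mainrmk}
When $\mu$ is minuscule, the target in (2) is a basic local Shimura variety. The uniformization theorem of Rapoport--Zink \cite{RZ} starts from a moduli problem and produces a discrete group acting on such a space. Theorem~\ref{thm:B} starts from the discrete group, and produces the period map and the family of Galois representations. It applies, for instance, to the tautological representation of a torsion-free cocompact lattice in $\SL_{d+1}$ acting on Drinfeld's half-space of dimension $d\ge2$. Indeed, the quotient is a ball quotient over $\C$, the connection $E_\rho$ is the uniformizing one by \cite{MY}, and it is rigid by \cite{Weil}.
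\end{mainrmk}

\begin{mainrmk}
These results are predicted by Simpson's conjecture that rigid local systems are of geometric origin, and they fall short of it. In particular, we do not prove that $\mathbf D$ agrees with the complex Riemann--Hilbert correspondence, as one expects from \cite{DLLZ}. We only show that the two differ by a permutation of a finite set. The covers in Theorem~\ref{thm:A}(3) are not shown to be finite. In Theorem~\ref{thm:B} we need the vanishing of $H^1$ on $X$, which is stronger than the vanishing of $H^1(\Gamma,\End^0\rho)$.
\end{mainrmk}

\subsection{Related works}

The construction in \cite{EG20} uses Fontaine--Laffaille modules and the Higgs--de Rham flow of \cite{LSZ}, so it needs a smooth model over an unramified base and a large prime. It also treats rigid connections that are not cohomologically rigid, which we do not. Petrov \cite{Petrov} proved that geometrically irreducible local systems are de Rham up to a twist at every prime. That gives the map $\mathbf D$; the content of Theorem~\ref{thm:A} is the description of its image. For automorphic connections on Shimura varieties, the image and the Hodge filtration are determined at every prime in \cite{DLLZ}.

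The functor $\rho\mapsto E_\rho$, and its relation with supersingular Gauss--Manin connections, is studied in Andr\'e's book \cite{Andre}. Shimizu \cite{Shimizu} proved a monodromy theorem for de Rham local systems with trivial connection on certain affinoids. Proposition~\ref{prop:constant} is a variant of his theorem in which only one component of the connection is assumed trivial. It rests on the theorem of Du \cite{Du}, proved for curves by Diao--Moon--Yao \cite{DMY2} using the relative $p$-adic differential equations of \cite{DMY1}. Families with basic Newton polygon and their period maps are the subject of \cite{HK}.

\subsection{Counting de Rham local systems}

As in \cite{EG18,EG20}, we prove surjectivity by showing that an injection between finite sets of equal size is a bijection. The sizes agree by the integrality theorem of \cite{EG18}. Injectivity, and the preservation of the condition $H^1=0$, follow from the de Rham comparison theorem. The remaining point is that $\mathbf D(\V)$ is irreducible. Cohomology does not detect this, since a Borel subgroup has the same invariants as the ambient group in every representation.

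We prove the stronger statement that the graded Higgs bundle of $\mathbf D(\V)$ is stable. The semistability of Higgs bundles attached to representations is due to Faltings \cite{Faltings}. To exclude subobjects of degree zero, we use the theorem of Deninger--Werner \cite{DW} that line bundles of degree zero come from characters, in the form given by Heuer \cite{Heuer}. Stability also identifies the Hodge filtration. No integral model of $X$ is used in this part.

\subsection{Locally trivial $p$-adic differential equations}

By Theorem~\ref{thm:A}, the connection $E_\rho$ is one component of $D_{\dR}(\L)$, for a de Rham local system $\L$ with coefficients in some field $F$. This component is \'etale locally trivial. The monodromy theorem supplies a Frobenius structure, which transports the triviality to the other components and across the singular locus of the special fiber. So the bundle on the relative Fargues--Fontaine curve attached to $\L$ is locally constant. Its Harder--Narasimhan filtration is then horizontal, hence trivial, and the bundle is basic.

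\subsection{Outline of contents}

Section~\ref{sec:prelim} recalls what we need about de Rham and semistable local systems. Section~\ref{sec:stable} proves stability. Section~\ref{sec:rigid} proves Theorem~\ref{thm:A} and Corollary~\ref{cor:ball}. Section~\ref{sec:unif} studies locally trivial connections and proves Theorem~\ref{thm:B}.

\subsection{Notation and Convention}\label{ss:notation}

\begin{itemize}
\item $F\subset K\subset\Qbar$ are finite extensions of $\Q_p$, and $K$ contains all conjugates of $F$. We write $\varpi$ for a uniformizer of $K$ and $k$ for its residue field, and put $W=W(k)$ and $K_0=W[1/p]$.
\item $X_K$ is a model of $X$ over $K$. We enlarge $F$ and $K$ freely. On projective varieties we identify algebraic and analytic objects, and their cohomology, by GAGA.
\item A \emph{connection} is a vector bundle with an integrable connection. Degrees are taken with respect to a fixed ample class. A connection has degree zero.
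\item An \emph{$F$-local system} is obtained from an \'etale $\mO_F$-local system by inverting $p$. It is \emph{de Rham} or \emph{semistable} if the underlying $\Q_p$-local system is. A $\Qbar$-local system is one obtained from an $F$-local system by extension of scalars.
\item In the term ``$F$-isocrystal'', the letter $F$ refers to Frobenius.
\end{itemize}

\section{De Rham local systems with coefficients}\label{sec:prelim}

This section contains no new results. We recall three objects attached to a de Rham local system: its connection, its bundle on the relative Fargues--Fontaine curve, and its log $F$-isocrystal.

\subsection{The connection}

Let $Z$ be a smooth rigid space over $K$ and let $\L$ be a de Rham $F$-local system of rank $n$ on $Z$. By \cite[\S\S7--8]{Scholze} and \cite{LZ}, there is a connection $D_{\dR}(\L)$, with a Griffiths transverse filtration by subbundles, and a filtered horizontal isomorphism $\L\otimes_{\Q_p}\mO\B_{\dR}\cong D_{\dR}(\L)\otimes\mO\B_{\dR}$. The action of $F\otimes_{\Q_p}K$ gives a decomposition
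\[
D_{\dR}(\L)=\bigoplus_{\sigma\colon F\to K}D_\sigma(\L).
\]
We write $D(\L)$ for the component at the inclusion $F\subset K$. Then
\begin{equation}\label{eq:comparison}
\L\otimes_F\mO\B_{\dR}\cong D(\L)\otimes_{\mO_Z}\mO\B_{\dR}.
\end{equation}
So $D(\L)$ has rank $n$, and $D$ commutes with $F$-linear tensor operations, with pullback, and with extension of $F$ and $K$. Moreover $D_\sigma(\L)=D(\L\otimes_{F,\sigma}\sigma F)$.

For $Z=X_K$, the comparison theorem \cite[Theorem~8.4]{Scholze} gives an isomorphism
\[
H^i_{\ett}(X,\L)\otimes_{\Q_p}B_{\dR}\cong H^i_{\dR}(X_K,D_{\dR}(\L))\otimes_KB_{\dR}.
\]
It is functorial, hence $F$-linear. Taking the component at the inclusion, we get
\begin{equation}\label{eq:dim}
\dim_FH^i_{\ett}(X,\L)=\dim_KH^i_{\dR}(X_K,D(\L)).
\end{equation}

\subsection{The bundle on the Fargues--Fontaine curve}

For a perfectoid space $S$ over $Z$, let $\mathrm{FF}_S$ be the relative Fargues--Fontaine curve of its tilt and let $\infty\colon S\hookrightarrow\mathrm{FF}_S$ be the canonical divisor.

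\begin{construction}\label{const:E}
The sheaf $\M_0=(D_{\dR}(\L)\otimes\mO\B_{\dR}^+)^{\nabla=0}$ is a $\B_{\dR}^+$-lattice in $\L\otimes_{\Q_p}\B_{\dR}$. Its position relative to $\L\otimes\B_{\dR}^+$ is given by the Hodge filtration, and recovers that filtration \cite[\S7]{Scholze}. Modifying $\L\otimes\mO_{\mathrm{FF}_S}$ along $\infty$ by this lattice gives a vector bundle $\mE(\L)$ on $\mathrm{FF}_S$, functorially in $S$. It carries an action of $F$, it is compatible with tensor operations, and its fiber along $\infty$ is $D_{\dR}(\L)\otimes\mO_S$. On a toric chart, it corresponds to the $(\varphi,\Gamma)$-module $\widetilde{\mathbf N}_{\dR}(\L)$ of \cite[\S10.1]{DMY1}.
\end{construction}

We write $\mE(D)$ for the bundle on $\mathrm{FF}_S$ attached to a $\varphi$-module $D$ over $K_0$.

\subsection{The log $F$-isocrystal}

\begin{setup}\label{setup}
Put $P_0=W\langle x_1,\dots,x_s,x_{s+1}^{\pm1},\dots,x_{d+1}^{\pm1}\rangle$ and $u=x_1\cdots x_s$. An affine formal scheme $\fZ$ over $\mO_K$ is \emph{small} if
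\begin{itemize}
\item it is given with an \'etale map to $\spf\,(P_0\otimes_W\mO_K)/(u-\varpi)$; and
\item for each nonempty $I\subset\{1,\dots,s\}$, the stratum $\{x_i=0,\ i\in I\}$ of $\fZ_k$ is nonempty and geometrically connected.
\end{itemize}
After an unramified extension of $K$, a quasi-compact strictly semistable formal scheme is covered by small ones.

Let $\fZ$ be small, with generic fiber $Z$. Let $P$ be the $(p,u)$-adically complete formally \'etale $P_0$-algebra lifting $\mO(\fZ_k)$, with the Frobenius $\varphi(x_i)=x_i^p$. Let $T$ be the generic fiber of $\spf P$. It is the union of the affinoids $\{|u|\le c\}$ for $c<1$, and $Z$ is the fiber of $T_K$ at $u=\varpi$. We write
\[
\Omega_{\log}=\bigoplus_j\mO_T\,d\log x_j,\qquad\Omega_{\rel}=\Omega_{\log}/\mO_T\,d\log u.
\]
\end{setup}

We use the following facts about semistable local systems; see \cite{DLMS}, \cite[\S4]{GY} and \cite[\S4]{Du}.
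\begin{enumerate}
\item[(S1)] A locally free log $F$-isocrystal $\mF$ on $\fZ_k$ over $W$ amounts to a vector bundle $M$ on $T$, with an integrable connection $\nabla\colon M\to M\otimes\Omega_{\log}$ and a horizontal isomorphism $\varphi^*M\cong M$. Let $\nabla_{\rel}$ be the induced connection with values in $\Omega_{\rel}$.
\item[(S2)] A local system $\L$ on $Z$ is \emph{semistable} if there is such an $\mF$ with a $\varphi$-equivariant isomorphism $\L\otimes_{\Q_p}\B_{\crys}\cong\B_{\crys}(\mF)$. In that case $\mF$ is functorial in $\L$, and the restriction of $(M,\nabla_{\rel})$ to $u=\varpi$ is $D_{\dR}(\L)$. The value of $\mF$ on $\mathbb A_{\crys}$ generates the lattice $\M_0$.
\end{enumerate}

\begin{theorem}[Du]\label{thm:Du}
Let $U$ be a quasi-compact separated smooth rigid space over $K$ and let $\L$ be a de Rham local system on $U$. After a finite extension of $K$, there are finitely many small formal schemes whose generic fibers form an \'etale cover of $U$, and on which $\L$ is semistable.
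\end{theorem}

\begin{proof}
By \cite[Theorem~1.4]{Du}, there is an \'etale cover of $U$ at whose classical points $\L$ is semistable. By \cite{Hartl}, after a finite extension of $K$, it is refined by generic fibers of strictly semistable formal schemes. On these, semistability at all classical points implies semistability \cite[Theorem~1.1]{GY}.
\end{proof}

Call $\mF$ \emph{constant} if it is pulled back from the log point $\operatorname{Spec}k$. This means that $M=D\otimes_{K_0}\mO_T$ and $\nabla=d+N\,d\log u$, for a $(\varphi,N)$-module $D$ over $K_0$.

\begin{lemma}\label{lem:constantE}
Suppose that $\L$ is semistable on $Z$ and that $\mF$ is constant. Then there is an $F$-linear isomorphism $\mE(D)\cong\mE(\L)$ over $Z_C$. Its fiber along $\infty$ identifies $D\otimes_{K_0}C$ with the horizontal sections of $D_{\dR}(\L)$ on $Z_C$.
\end{lemma}

\begin{proof}
Choose a compatible system $\varpi^\flat$ of $p$-power roots of $\varpi$, and send $u$ to $[\varpi^\flat]$. This identifies the value on $A_{\crys}(\mO_C)$ of the isocrystal on the log point with $D\otimes B_{\crys}^+$. By base change, the value of $\mF$ on $\mathbb A_{\crys}$ over $Z_C$ is $D\otimes\B_{\crys}^+$. So (S2) gives a $\varphi$-equivariant isomorphism $\L\otimes\B_{\crys}\cong D\otimes\B_{\crys}$, and hence an isomorphism between $\L\otimes\mO_{\mathrm{FF}}$ and $\mE(D)$ away from $\infty$. It carries $\M_0$ to $D\otimes\B_{\dR}^+$, so it extends to $\mE(\L)\cong\mE(D)$. Along $\infty$ the element $[\varpi^\flat]$ becomes $\varpi$, and we obtain the horizontal isomorphism $D\otimes\mO_Z=M|_{u=\varpi}=D_{\dR}(\L)$.
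\end{proof}

\section{Stability of Hodge bundles}\label{sec:stable}

The goals of this section are the following.
\begin{itemize}
\item Show that a geometrically irreducible de Rham local system has a stable Higgs bundle.
\item Deduce that its connection is irreducible and determines the Hodge filtration.
\end{itemize}

\begin{definition}
Let $E$ be a connection of rank $n$ on $X$, and let $\Fil$ be a Griffiths transverse filtration by subbundles. The connection induces a Higgs field $\theta\colon\gr^jE\to\gr^{j-1}E\otimes\Omega^1_X$. We call $\Fil$ \emph{stable} if every graded $\theta$-stable subsheaf $\mG\subset\gr E$ with $0<\operatorname{rk}\mG<n$ has negative degree.
\end{definition}

\subsection{Line bundles on the universal cover}

Let $Y$ be a connected smooth projective curve over $\Qbar$. Let $\widetilde Y\to Y_C$ be its universal pro-finite \'etale cover, and let $\widehat\mO$ be the completed structure sheaf of the pro-\'etale site.

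\begin{lemma}[Deninger--Werner, Heuer]\label{lem:DW}
We have $\widehat\mO(\widetilde Y)=C$. If $N$ is a line bundle of degree zero on $Y$, then $N\otimes\widehat\mO$ is trivial on $\widetilde Y$.
\end{lemma}

\begin{proof}
The primitive comparison theorem gives $H^0(\widetilde Y,\widehat\mO)=C$ and $H^1(\widetilde Y,\widehat\mO)=0$; see \cite[\S4]{Heuer}. Also $H^1(\widetilde Y,\mu_a)=0$ for all $a$. The logarithm sequence
\[
0\to\mu_{p^\infty}\to1+\mathfrak m_C\widehat\mO^+\to\widehat\mO\to0
\]
therefore shows that $H^1(\widetilde Y,1+\mathfrak m_C\widehat\mO^+)=0$.

Choose $K$ so that $N$ is defined over $K$ and $Y$ has a regular semistable model over $\mO_K$. The component group of the N\'eron model of the Jacobian is finite. Hence a power of $N$ extends to the model with degree zero on each component of the special fiber. Since $k$ is finite, a further power $N^a$ has an extension which is trivial on the special fiber. The class of $N^a$ then comes from $1+\mathfrak m_C\widehat\mO^+$, so it dies on $\widetilde Y$. By the Kummer sequence, so does the class of $N$.
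\end{proof}

\subsection{Stability}

\begin{proposition}\label{prop:stable}
Let $\L$ be a de Rham $F$-local system on $X_K$ whose restriction to $X$ is absolutely irreducible. Then the Hodge filtration of $E=D(\L)\otimes_K\Qbar$ is stable.
\end{proposition}

\begin{proof}
Suppose that $\mG\subset\gr E$ is graded and $\theta$-stable, of rank $e$ with $0<e<n$, and that $\deg\mG\ge0$. We may assume that $\mG$ is saturated and defined over $K$.

\medskip
\noindent\textbf{Step 1.} (Reduction to curves.) The sheaf $\mG$ is a subbundle outside a closed set of codimension at least two. A general complete intersection curve $Y$ avoids this set, and $\pi_1(Y)\to\pi_1(X)$ is surjective. The restriction $\mG|_Y$ is a graded $\theta$-stable subbundle of nonnegative degree. So we may assume that $X=Y$ is a curve and that $\mG$ is a subbundle.

\medskip
\noindent\textbf{Step 2.} (A line in $\wedge^e\L\otimes\widehat\mO$.) Put $N=\det\mG$. It is a graded $\theta$-stable line subbundle of $\gr(\wedge^eE)$. So it lies in one piece $\gr^j(\wedge^eE)$, and it is killed by $\theta$.

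Let $\mO\C=\gr^0\mO\B_{\dR}$, with its Higgs field $\Theta$. Locally $\mO\C$ is a polynomial ring over $\widehat\mO$, and $\ker\Theta=\widehat\mO$ \cite[\S6]{Scholze}. Taking $\gr^0$ of \eqref{eq:comparison} gives
\[
\L\otimes_F\mO\C\cong\bigoplus_i\gr^iD(\L)\otimes\mO\C(-i),
\]
and this isomorphism carries $1\otimes\Theta$ to $\theta\otimes1+1\otimes\Theta$. Take $e$-th exterior powers and kernels of the Higgs fields. Trivializing the Tate twist over $C$, we obtain an injection
\[
\alpha\colon N\otimes\widehat\mO\hookrightarrow\wedge^e\L\otimes_F\widehat\mO
\]
on the pro-\'etale site of $Y_C$. Over $\mO\C$, its image generates the determinant of a direct summand of rank $e$. Hence the sections in the image of $\alpha$ satisfy the Pl\"ucker relations.

\medskip
\noindent\textbf{Step 3.} (The line is constant.) Choose an effective divisor $R$ of degree $\deg N$ and put $N'=N(-R)\subset N$. By Lemma~\ref{lem:DW}, the sheaf $N'\otimes\widehat\mO$ has a generator $w$ on $\widetilde Y$, and $w$ is unique up to $C^\times$. On $\widetilde Y$ the local system $\L$ is constant, say with value $V$. So
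\[
\alpha(w)\in\wedge^eV\otimes_F\widehat\mO(\widetilde Y)=\wedge^e(V\otimes_FC).
\]
This vector is nonzero and decomposable, and $\pi_1(Y)$ preserves the line it spans. It therefore defines a $\pi_1(Y)$-stable subspace of dimension $e$ in $V\otimes_FC$. This contradicts absolute irreducibility.
\end{proof}

\begin{corollary}\label{cor:irred}
In the situation of Proposition~\ref{prop:stable}, the connection $D_\sigma(\L)\otimes_K\Qbar$ is irreducible for every $\sigma$.
\end{corollary}

\begin{proof}
Replacing $\L$ by $\L\otimes_{F,\sigma}\sigma F$, we may take $\sigma$ to be the inclusion. A subconnection has degree zero. With the induced filtration, its associated graded sheaf is a graded $\theta$-stable subsheaf of $\gr E$ of the same rank and degree. By stability, that rank is $0$ or $n$.
\end{proof}

The following uniqueness statement is known \cite{LSZ}. We include the short proof.

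\begin{lemma}\label{lem:unique}
Two stable filtrations $\Fil_1,\Fil_2$ on a connection $E$ agree up to a shift.
\end{lemma}

\begin{proof}
Let $a$ be the largest integer such that $\Fil_1^i\subset\Fil_2^{i+a}$ for all $i$. After a shift, $a=0$. The identity of $E$ then induces a nonzero graded morphism of Higgs bundles $f\colon\gr_1E\to\gr_2E$. If $\ker f\neq0$, then $\ker f$ has negative degree. The image of $f$ then has positive degree and rank less than $n$, which is impossible. So $\det f$ is a nonzero endomorphism of $\det E$, and $f$ is an isomorphism. Hence the subbundles $\Fil_1^i\subset\Fil_2^i$ have equal ranks, and they coincide.
\end{proof}

\section{Rigid connections}\label{sec:rigid}

In this section we construct the map $\mathbf D$ and prove Theorem~\ref{thm:A} and Corollary~\ref{cor:ball}. Fix $n$ and $m$.

\subsection{Three finite sets}

Let $\Rig_{\mathrm B}$ be the analogue of $\Rig_{\dR}$ for complex local systems on the manifold $X(\C)$ defined by $\iota$. There are finitely many possible determinants. For each of them, the cohomologically rigid local systems are isolated points of a moduli space of finite type. So $\Rig_{\mathrm B}$ is finite.

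\begin{theorem}[{Esnault--Groechenig \cite[Theorem~1.1]{EG18}}]\label{thm:EG}
Every member of $\Rig_{\mathrm B}$ comes from a local system of projective modules over the ring of integers of a number field.
\end{theorem}

\begin{lemma}\label{lem:count}
The sets $\Rig_{\ett}$, $\Rig_{\mathrm B}$ and $\Rig_{\dR}$ have the same finite cardinality.
\end{lemma}

\begin{proof}
The complex Riemann--Hilbert correspondence identifies $\Rig_{\mathrm B}$ with $\Rig_{\dR}$. The group $\pi_1^{\ett}(X)$ is the profinite completion of $\pi_1(X(\C))$, and \'etale cohomology agrees with singular cohomology. So restriction and $\iota$ give an injection $\Rig_{\ett}\to\Rig_{\mathrm B}$. By Theorem~\ref{thm:EG}, the isomorphism $\iota^{-1}$ carries each member of $\Rig_{\mathrm B}$ to a representation conjugate to one with values in some $\GL_n(\mO_F)$. Such a representation extends to the profinite completion. Hence the injection is surjective.
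\end{proof}

\subsection{De Rham descents}\label{ss:descent}

\begin{definition}
A \emph{de Rham descent} of a $\Qbar$-local system $\V$ on $X$ consists of fields $F\subset K$ as in \S\ref{ss:notation} and a de Rham $F$-local system $\L$ on $X_K$ with $\L|_X\otimes_F\Qbar\cong\V$. We then put $\mathbf D(\V)=D(\L)\otimes_K\Qbar$.
\end{definition}

\begin{theorem}[{Petrov \cite[Theorem~1]{Petrov}}]\label{thm:Petrov}
Let $\L$ be a $\Qbar$-local system on $X_K$ whose restriction to $X$ is irreducible. Then $\L\otimes\chi$ is de Rham for some continuous character $\chi\colon\Gal_K\to\Qbar^\times$.
\end{theorem}

\begin{lemma}\label{lem:descent}
Every $\V\in\Rig_{\ett}$ has a de Rham descent. The connection $\mathbf D(\V)$ does not depend on the descent, and its filtration depends on it only through a shift.
\end{lemma}

\begin{proof}
The first part is Simpson's argument \cite[Theorem~4]{Simpson}. We may assume that $X_K$ has a rational point, so that $\pi_1^{\ett}(X_K)=\pi_1^{\ett}(X)\rtimes\Gal_K$. Let $\V$ be given by $\psi\colon\pi_1^{\ett}(X)\to\GL_n(F)$. The group $\Gal_K$ permutes the finite set $\Rig_{\ett}$. The stabilizer of $\V$ is defined by equalities of traces, so it is closed, hence open. Enlarging $K$, we may assume that it is all of $\Gal_K$.

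The image of $\psi$ spans the matrix algebra $M_n(F)$. So each $g\in\Gal_K$ determines a unique $A(g)\in\PGL_n(F)$ with $\psi(g\gamma g^{-1})=A(g)\psi(\gamma)A(g)^{-1}$ for all $\gamma$, and $A$ is a continuous homomorphism. The map $\SL_n(F)\to\PGL_n(F)$ is an isomorphism on small open subgroups, so $A$ lifts to $\SL_n(F)$ after we enlarge $K$. Thus $\psi$ extends to $\pi_1^{\ett}(X_K)$. Theorem~\ref{thm:Petrov} now gives a de Rham descent.

Let $\L$ and $\L'$ be two descents, which we may take over the same $F$ and $K$. By Schur's lemma $\L'\cong\L\otimes\chi$ for a character $\chi$ of $\Gal_K$. This character is a subobject of $\Hom(\L,\L')$, so it is de Rham. Then $D(\chi)$ is the trivial connection of rank one, and its filtration has a single jump.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

\noindent\textbf{Step 1.} ($\mathbf D$ maps $\Rig_{\ett}$ to $\Rig_{\dR}$.) Let $\V\in\Rig_{\ett}$ have the de Rham descent $\L$, and put $E=\mathbf D(\V)$. By Corollary~\ref{cor:irred}, $E$ is irreducible. Applying \eqref{eq:dim} to $(\det\L)^{\otimes m}$ with $i=0$, we see that $(\det E)^{\otimes m}$ has a nonzero horizontal section, so it is trivial. Applying \eqref{eq:dim} to $\End^0\L$ with $i=1$ gives $H^1_{\dR}(X,\End^0E)=0$.

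\medskip
\noindent\textbf{Step 2.} (Bijectivity.) Suppose that $\mathbf D(\V)\cong\mathbf D(\V')$, and choose descents $\L,\L'$ over the same fields. Applying \eqref{eq:dim} to $\Hom(\L,\L')$ with $i=0$ gives a nonzero map $\V\to\V'$. It is an isomorphism, as both are irreducible. So $\mathbf D$ is injective. By Lemma~\ref{lem:count} it is bijective, which proves (1).

\medskip
\noindent\textbf{Step 3.} (Hodge filtrations.) By \cite[Lemma~4.5]{Simpson}, the connection $E\otimes_\iota\C$ underlies a polarized complex variation of Hodge structure. Since $E$ is irreducible, the associated Higgs bundle is stable \cite[Theorem~1]{Simpson}. So the complex Hodge filtration is a stable filtration of $E$. By Proposition~\ref{prop:stable}, so is the $p$-adic one. Lemma~\ref{lem:unique} gives (2).

\medskip
\noindent\textbf{Step 4.} (Frobenius structures.) Apply Theorem~\ref{thm:Du} to $\L$. By (S2), the connection underlying each of the resulting log $F$-isocrystals is the pullback of $\bigoplus_\sigma D_\sigma(\L)$. The local system $\L\otimes_{F,\sigma}\sigma F$ is a de Rham descent of a member of $\Rig_{\ett}$. So each $D_\sigma(\L)\otimes_K\Qbar$ is cohomologically rigid by Step~1. This proves (3). \qed

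\begin{remark}
Suppose that $X$ comes from a variety over $\overline\Q$. The set of cohomologically rigid connections, with their stable filtrations, does not change under extension of algebraically closed base fields (cf.\ \S\ref{ss:proofB}). So Theorem~\ref{thm:A} shows that the filtered connections $\mathbf D(\V)$ are defined over $\overline\Q$. It also shows that the list of their Hodge types, taken up to shift, depends neither on $p$ nor on the embedding $\overline\Q\subset\Qbar$.
\end{remark}

\subsection{Proof of Corollary~\ref{cor:ball}}

Assume (2). Then $\gr E\cong\Fil^1\otimes(\mO\oplus T_{X'})$. The rational Chern classes of the connection $E$ vanish. For a bundle of rank $d+1$, the class $2(d+1)c_2-d\,c_1^2$ is unchanged by twisting with a line bundle. So it vanishes for $\mO\oplus T_{X'}$, which gives (1).

Assume (1). By Yau's theorem \cite{Yau}, $X(\C)$ is the quotient of the complex ball by a cocompact lattice in $\mathrm{PU}(d,1)$. By Selberg's lemma, the preimage of this lattice in $\mathrm{SU}(d,1)$ has a torsion-free subgroup $\Lambda$ of finite index. Let $X'\to X$ be the corresponding cover, so that $\pi_1(X'(\C))=\Lambda$. The standard representation of $\Lambda$ is irreducible by Borel's density theorem. As $d\ge2$, Weil's theorem \cite{Weil} gives $H^1(\Lambda,\mathfrak{sl}_{d+1}(\C))=0$. So the associated connection $E$ is cohomologically rigid. Its complex Hodge filtration is the tautological line bundle on the ball in $\mathbb P^d$, for which the Kodaira--Spencer map is an isomorphism. Theorem~\ref{thm:A} gives (2). \qed

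\section{Locally trivial connections and uniformization}\label{sec:unif}

In this section we show that triviality of the single component $D(\L)$ forces the log $F$-isocrystal of $\L$ to be constant. We then deduce Theorem~\ref{thm:B}.

\subsection{Dwork's trick}

Keep Set-up~\ref{setup}. For $1\le i\le s$, put
\[
Y_i=\{x_i=0\}\subset T,\qquad T_i^\circ=\{|x_j|=1\text{ for all }j\neq i\}\subset T,\qquad Y_i^\circ=Y_i\cap T_i^\circ.
\]
So $Y_i$ is the generic fiber of a smooth lift to $W$ of the $i$-th component of $\fZ_k$. In the coordinates $(x_j)_{j\ne i}$ and $u$ we have $T_i^\circ=Y_i^\circ\times\{|u|<1\}$. The projection $\mathrm{pr}\colon T_i^\circ\to Y_i^\circ$ commutes with $\varphi$, and it identifies $\mathrm{pr}^*\Omega^1_{Y_i^\circ}$ with $\Omega_{\rel}$.

Let $T'$ be $T$ or one of the $T_i^\circ$. A \emph{$\varphi$-module} on $T'$ is a vector bundle $M$ with an isomorphism $\varphi^*M\cong M$.

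\begin{lemma}\label{lem:Dwork}
For $\varphi$-modules $M_1,M_2$ on $T'$, reduction modulo $u$ is a bijection
\[
\Hom_\varphi(M_1,M_2)\isom\Hom_\varphi(M_1/u,M_2/u).
\]
Suppose that $M_1$ and $M_2$ have $\varphi$-compatible connections with values in $\Omega_{\rel}$. Then a morphism is horizontal if its reduction is.
\end{lemma}

\begin{proof}
Put $M=\Hom(M_1,M_2)$. We must compare the $\varphi$-invariant sections of $M$ and $M/u$. Since $\varphi(u)=u^p$, an invariant section divisible by $u$ is divisible by every power of $u$. It therefore vanishes. This proves injectivity.

As $T'$ is quasi-Stein, an invariant section of $M/u$ lifts to a section $v$ of $M$. Write $\varphi(v)-v=uv'$. Then $\varphi^{a+1}(v)-\varphi^a(v)=u^{p^a}\varphi^a(v')$. The map $\varphi$ sends each affinoid $\{|u|\le c\}$ into itself, so it acts on the sections of $M$ there by a bounded operator. Hence $\varphi^a(v')$ grows at most exponentially in $a$, and $\varphi^a(v)$ converges to an invariant lift.

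For the last assertion, apply injectivity to the invariant section $\nabla_{\rel}(v)$ of the $\varphi$-module $M\otimes\Omega_{\rel}$.
\end{proof}

We also need the following full faithfulness theorem.

\begin{theorem}[{Kedlaya \cite[Theorem~6.4.5]{KedI}, \cite[Theorem~4.2.1]{KedII}}]\label{thm:Ked}
Let $Y$ be a smooth variety over $k$ with a strict normal crossings divisor. The restriction functor from locally free convergent log $F$-isocrystals on $Y$ to convergent $F$-isocrystals on the complement of the divisor is fully faithful.
\end{theorem}

\subsection{Constancy of the isocrystal}

\begin{proposition}\label{prop:constant}
Let $\fZ$ be small and let $\L$ be a semistable $F$-local system of rank $n$ on $Z$. If the connection $D(\L)$ is trivial, then the log $F$-isocrystal $\mF$ of $\L$ is constant.
\end{proposition}

\begin{proof}
Let $M$ be the module of (S1). It has rank $n[F:\Q_p]$, and $F$ acts on it by functoriality. Put $M_i=M|_{Y_i}$. The restriction of $\Omega_{\rel}$ to $Y_i$ is free on the $d\log x_j$ with $j\ne i$. So $(M_i,\nabla_{\rel},\varphi)$ is a log $F$-isocrystal on the $i$-th component of $\fZ_k$, with poles along the other components.

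\medskip
\noindent\textbf{Step 1.} ($M_i$ is constant on $Y_i^\circ$.) By Lemma~\ref{lem:Dwork}, there is a unique $\varphi$-equivariant isomorphism $\mathrm{pr}^*(M_i|_{Y_i^\circ})\cong M|_{T_i^\circ}$ reducing to the identity. It is $F$-linear and compatible with $\nabla_{\rel}$. Restrict it to $u=\varpi$. This identifies the connection $M_i|_{Y_i^\circ}\otimes_{K_0}K$ with the restriction of $D_{\dR}(\L)$ to the open subset $Y_{i,K}^\circ$ of $Z$.

Let $D_i$ be the space of horizontal sections of $M_i$ on $Y_i^\circ$. It is a finite $F\otimes_{\Q_p}K_0$-module, on which $\varphi$ acts bijectively. Frobenius permutes the factors of $F\otimes_{\Q_p}K_0$ transitively. So $D_i$ is free, say of rank $n'$. Now $D_i\otimes_{K_0}K$ is the space of horizontal sections of $D_{\dR}(\L)$ on $Y_{i,K}^\circ$. Its component at the inclusion $F\subset K$ has dimension $n$, because $D(\L)$ is trivial and $Y_i^\circ$ is geometrically connected. Hence $n'=n$, and $\dim_{K_0}D_i$ is the rank of $M$. Therefore $D_i\otimes\mO_{Y_i^\circ}\to M_i|_{Y_i^\circ}$ is an isomorphism.

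\medskip
\noindent\textbf{Step 2.} ($M/u$ is constant.) By Theorem~\ref{thm:Ked}, the isomorphism of Step~1 extends to $D_i\otimes\mO_{Y_i}\cong M_i$. Each intersection $Y_i\cap Y_j$ is geometrically connected. So both $D_i$ and $D_j$ restrict isomorphically onto the space of $\nabla_{\rel}$-horizontal sections of $M|_{Y_i\cap Y_j}$. The resulting isomorphisms $D_i\cong D_j$ are compatible, as one sees on the nonempty intersection of all the $Y_i$. Call the common $\varphi$-module $D$. The sequence
\[
0\to\mO_T/u\to\prod_i\mO_{Y_i}\to\prod_{i<j}\mO_{Y_i\cap Y_j}
\]
is exact. Hence the sections glue to a horizontal $\varphi$-equivariant isomorphism $D\otimes\mO_T/u\cong M/u$.

\medskip
\noindent\textbf{Step 3.} ($M$ is constant.) By Lemma~\ref{lem:Dwork}, this lifts to a $\varphi$-equivariant isomorphism $D\otimes\mO_T\cong M$, under which $\nabla_{\rel}$ kills $D$. So $\nabla=d+N\,d\log u$ with $N\in\End(D)\otimes\mO(T)$. Compatibility with Frobenius gives $N\varphi=p\varphi N$, and integrability gives $\nabla_{\rel}N=0$. By the second relation, $N\bmod u$ is a constant $N_0\in\End(D)$. Both $N$ and $N_0$ are invariant sections of a Frobenius twist of $\End M$, and they agree modulo $u$. So $N=N_0$ by Lemma~\ref{lem:Dwork}.
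\end{proof}

\subsection{Uniformization}

The next statement does not assume rigidity. It applies, for example, to irreducible summands of Gauss--Manin connections.

\begin{theorem}\label{thm:unif}
Let $\L$ be a de Rham $F$-local system of rank $n$ on $X_K$ whose restriction to $X$ is absolutely irreducible. Let $\widetilde X\to X_C^{\an}$ be a connected \'etale $\Gamma$-torsor. Suppose that $D(\L)\otimes_KC\cong E_\rho$ for some $\rho\colon\Gamma\to\GL_n(C)$. Then there are a basic element $b$ for $G=\Res_{F/\Q_p}\GL_n$, a homomorphism $r\colon\Gamma\to J_b(\Q_p)$ inducing $\rho$, and an $r$-equivariant $F$-linear isomorphism $\mE_b\cong\mE(\L)$ over $\widetilde X$.
\end{theorem}

\begin{proof}
\noindent\textbf{Step 1.} ($\mE(\L)$ is locally constant.) The connection $E_\rho$ is trivial on the members of a finite affinoid \'etale cover of $X_C^{\an}$. After we enlarge $K$, this cover descends to affinoids $U$ over $K$. The $K$-Banach space $C$ has an orthogonal basis, so taking horizontal sections on $U$ commutes with $\widehat\otimes_KC$. Hence $D(\L)$ is trivial on each $U$.

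By Theorem~\ref{thm:Du}, we may refine the cover by the generic fibers $Z_j$ of finitely many small formal schemes on which $\L$ is semistable. Proposition~\ref{prop:constant} and Lemma~\ref{lem:constantE} give $\varphi$-modules $D_j$ with $F$-action and isomorphisms
\[
\alpha_j\colon\mE(D_j)\isom\mE(\L)\quad\text{over }Z_{j,C},
\]
whose fibers along $\infty$ are horizontal trivializations of $D_{\dR}(\L)$.

\medskip
\noindent\textbf{Step 2.} ($\mE(\L)$ is basic.) Fix $\lambda\in\Q$, and let $D_j^{\le\lambda}\subset D_j$ be the sum of the isoclinic parts of slope at most $\lambda$. At each geometric point, $\alpha_j(\mE(D_j^{\le\lambda}))$ is the step of slopes $\ge-\lambda$ in the Harder--Narasimhan filtration of $\mE(\L)$. This does not depend on $j$. So the horizontal subbundles $D_j^{\le\lambda}\otimes\mO$ of $D_{\dR}(\L)$ have the same fibers on overlaps. They descend to an $F$-stable subconnection of $D_{\dR}(\L)$ on $X_C$.

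By Corollary~\ref{cor:irred}, the connection $D(\L)\otimes_KC$ is irreducible. So the component of our subconnection at the inclusion $F\subset K$ has rank $0$ or $n$. Since $D_j^{\le\lambda}$ is free over $F\otimes_{\Q_p}K_0$, it is $0$ for all $j$ or equal to $D_j$ for all $j$. As $\lambda$ is arbitrary, the $D_j$ are isoclinic of one common slope. Therefore all the $\mE(D_j)$ are $F$-linearly isomorphic, over $C$, to $\mE_b$ for one basic $b$.

\medskip
\noindent\textbf{Step 3.} (The homomorphism $r$.) Put $J=J_b(\Q_p)$. It is the unit group of a central simple $F$-algebra $A$ of degree $n$. So the map $J\to(A\otimes_FC)^\times=\GL_n(C)$ is injective.

Let $\mathcal P$ be the \'etale sheaf on $X_C^{\an}$ of $F$-linear isomorphisms $\mE_b\cong\mE(\L)$. Since $b$ is basic, the automorphisms of $\mE_b$ over a base $S$ are the continuous maps $|S|\to J$ \cite[\S III.4]{FS}. On a connected rigid space, such a map is constant. Hence, by Step~2, $\mathcal P$ is a torsor under the constant sheaf on the abstract group $J$.

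Take the fiber along $\infty$, and then the component at $F\subset C$. By Step~1, this embeds $\mathcal P$, compatibly with $J\subset\GL_n(C)$, in the sheaf of horizontal frames of $E_\rho$. On $\widetilde X$ the latter is the constant sheaf $\GL_n(C)$. So $\mathcal P$ defines a locally constant map from $\widetilde X$ to the set $\GL_n(C)/J$. It is constant, since $\widetilde X$ is connected. Thus $\mathcal P$ has a section $\alpha$ on $\widetilde X$. The action of $\Gamma$ on the $J$-torsor $\mathcal P(\widetilde X)$ defines a homomorphism $r\colon\Gamma\to J$ for which $\alpha$ is equivariant. The image of $\alpha$ is a horizontal frame of $E_\rho$ on $\widetilde X$, so $r$ induces $\rho$ up to conjugation.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}\label{ss:proofB}

A subconnection of $E_\rho$ pulls back to a constant subbundle on the connected space $\widetilde X$, so it comes from a subrepresentation of $\rho$. Hence $E_\rho$ is irreducible, and it is a cohomologically rigid connection on $X_C$. Such connections are isolated points of moduli spaces of finite type over $\Qbar$ \cite{SimpsonModuli}, so $E_\rho$ descends to $X$. By Theorem~\ref{thm:A}, we have $E_\rho\cong D(\L)\otimes_KC$ for a de Rham $F$-local system $\L$ whose restriction to $X$ is absolutely irreducible. Theorem~\ref{thm:unif} gives $b$ and $r$, and proves (1).

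For (2), recall the moduli description of $\Sht_{G,b,\mu,\GL_n(\mO_F)}$ \cite[Lecture~23]{SW}. It classifies modifications of $\mE_b$ along $\infty$ that are bounded by $\mu$ and geometrically trivial, together with an $\mO_F$-lattice in the corresponding $F$-local system. Let $\mu$ be given by the Hodge types of the $D_\sigma(\L)$, with the sign convention of \emph{loc.\ cit.} Over $\widetilde X$, Construction~\ref{const:E} and Theorem~\ref{thm:unif} exhibit $\L\otimes\mO_{\mathrm{FF}}$ as a modification of $\mE_b$ of type $\mu$. A lattice $\L^\circ\subset\L$ on $X_K$ then defines the required morphism. It is $r$-equivariant, since $\L^\circ$ and $\mE(\L)$ are pulled back from $X$. Its period map records the Hodge filtrations of the $D_\sigma(\L)$ in the horizontal frame given by $\alpha$. For $\sigma$ the inclusion, this is the complex Hodge filtration, by Theorem~\ref{thm:A}(2).

For (3), suppose that the period map is constant. Then the filtration of each $D_\sigma(\L)$ is horizontal, so it has a single jump by Corollary~\ref{cor:irred}. Hence the Hodge filtration of $\End_F\L$ is trivial, and $\mE(\End_F\L)=\End_F\L\otimes\mO_{\mathrm{FF}}$. Over $\widetilde X$, this bundle is $\End_F(\mE_b)$. Taking sections on the Fargues--Fontaine curve, we find that $\End_F\L$ is the constant local system $A$ on $\widetilde X$, with $\Gamma$ acting by conjugation through $r$. This action preserves the lattice $\End_{\mO_F}\L^\circ$. So $r(\Gamma)$ is bounded modulo the center of $J$. Since $\det\rho$ has finite order, $\rho(\Gamma)$ is bounded. \qed

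\end{document}
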